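\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\def\dd{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\T}{\mathbb T^2}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\left\langle#1\right\rangle}

\title{Propagation of chaos for point vortices of both signs in a lake}
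\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ point vortices of circulations $\pm1/N$ in a periodic lake, with independent initial data, no cutoff and no noise. Two opposite vortices can form an arbitrarily fast dipole, and the modulated energy is no longer bounded from below.

If the depth is, for instance, a Morse function or a non-constant analytic function, we prove propagation of chaos on every time interval. The limit is a two-fluid system when the self-interactions are of order one, and the lake equations when they vanish slowly. In the first case the joint law of all the vortices even stays contiguous to the product law. If the depth is constant, which is the classical two-sign Euler vortex gas, we prove propagation of chaos on a time interval independent of $N$. In all these cases the vortices follow the mean-field characteristics and the fluctuations are Gaussian.

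The proof bounds the likelihood ratio along the flow. Over a slope, self-induction pulls dipoles apart. Over a flat bottom, their size is controlled by an almost conserved energy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lake equations}

The subject of this article is the collective motion of a large number of small vortices of both signs in a lake. The lake is the torus $\T=\mathbb R^2/\mathbb Z^2$, with a smooth depth $b>0$ normalised by $\int b=1$. A small vortex is carried by the flow, and it also propels itself along the field
\begin{equation*}
V:=-\frac{\nabla^\bot b}{b}
\end{equation*}
in a direction given by its sign. One therefore expects the macroscopic model
\begin{equation}\label{lake}
\left\{\begin{aligned}
&\partial_t\rho_\pm+\div\big((u\pm\alpha V)\rho_\pm\big)=0,\\
&\div(bu)=0,\qquad \textstyle\int bu=0,\qquad \curl u=\omega-b\int\omega,
\end{aligned}\right.
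\end{equation}
where
\begin{itemize}
\item $\rho_+$ and $\rho_-$ are the densities of positive and negative vortices,
\item $\omega:=\rho_+-\rho_-$ is the vorticity, and $b\int\omega$ is a neutralising background which vanishes for a neutral gas,
\item $\alpha\geq0$ is the strength of the self-interaction.
\end{itemize}

For $\alpha=0$, the vorticity solves the lake equations, and the Euler equations if $b=1$. For $\rho_-=0$ one finds the forced lake equations of \cite{DS,Menard}. In general the equation for $\omega$ is not closed: with $\rho:=\rho_++\rho_-$,
\begin{equation*}
\partial_t\omega+\div(u\omega+\alpha V\rho)=0,\qquad \partial_t\rho+\div(u\rho+\alpha V\omega)=0.
\end{equation*}
The usual symmetrisation removes the leading singularity of the product $u\omega$, but not that of $u\rho$.

\subsection{Point vortices for the lake equations}

Let $K_b(x,y)$ be the velocity created at $x$ by a unit vortex at $y$ (see Section~\ref{sec:2}). We study the system
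\begin{equation}\label{pv}
\dot q_i=\sigma_i\alpha_NV(q_i)+\frac1N\sum_{j\neq i}\sigma_jK_b(q_i,q_j),\qquad \sigma_i\in\{+1,-1\}.
\end{equation}
For cores of size $\varepsilon_N$ one has $\alpha_N=|\ln\varepsilon_N|/(4\pi N)$. The self-induced term was found by Richardson \cite{Richardson} and justified for finitely many vortices in \cite{DVS,HLM}. Ménard \cite{Menard} proved the mean-field limit of \eqref{pv} in the plane when all the $\sigma_i$ are equal. For $b=1$, \eqref{pv} is the Helmholtz--Kirchhoff system.

Two vortices of the same sign at a small distance $d$ turn around each other. Two opposite vortices travel together at a speed of order $1/(Nd)$. Among $N$ independent points the smallest distance is of order $1/N$, so dipoles of macroscopic speed are present from the start with positive probability. The problem is to show that the dynamics does not create enough of them to modify the transport of $\rho$.

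\subsection{Mean-field limits}

For smooth kernels, the mean-field limit and its Gaussian fluctuations go back to Braun and Hepp \cite{BH}.

For Euler vortices of one sign, the limit was obtained by Schochet \cite{Schochet} along subsequences, and by Serfaty \cite{Serfaty} and Rosenzweig \cite{Rosenzweig} with a modulated energy. This is also the method of \cite{Menard}. With both signs, a single dipole can make this energy arbitrarily negative.

With both signs, Goodman, Hou and Lowengrub \cite{GHL} proved convergence for Euler vortices starting on a grid. Schochet \cite{Schochet} obtained weak solutions of the vorticity equation from randomised data, and Hauray \cite{Hauray} treated kernels less singular than the Biot--Savart kernel. For viscous vortices of both signs, propagation of chaos is proved in \cite{FW,FHM,Wynter}, using the diffusion in an essential way.

Without diffusion, the relative entropy method of Jabin and Wang \cite{JW} applies when a certain symmetrised two-particle kernel is bounded. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} only requires this kernel to be square integrable. For two opposite vortices it has size $|x-y|^{-1}$, and both conditions fail. See also \cite{NS} for a recent deterministic method for identical particles.

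For systems of order two, Duerinckx and Jabin \cite{DJ} passed the $L^2$ threshold by using the regularising effect of free transport, and derived the planar Vlasov--Poisson equation. Three-dimensional results are in \cite{NN,Coulomb}.

To our knowledge, propagation of chaos for inviscid vortices of exactly opposite circulations, with general smooth densities, was not known on any fixed time interval, in a lake or for the Euler equations.

\subsection{Notations and assumptions}

\subsubsection{Notations}
\begin{itemize}
\item A point $r\in\T$ is identified with its representative in $[-\frac12,\frac12)^2$. We set $r^\bot=(-r_2,r_1)$ and $K(r):=r^\bot/(2\pi|r|^2)$.
\item We write $z=(x,\sigma)\in\mathcal Z:=\T\times\{\pm1\}$, $z_i=(q_i,\sigma_i)$, $Z_N=(z_1,\dots,z_N)$ and $d_{ij}=|q_i-q_j|$.
\item $(\rho_\pm,u)$ is the solution of \eqref{lake} \emph{with parameter $\alpha_N$}, and
\begin{equation*}
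f_t(z):=\rho_\sigma(t,x),\quad \phi_t:=\ln(f_t/b),\quad U(t,z):=u(t,x)+\sigma\alpha_NV(x).
\end{equation*}
\item $\P$ and $\E$ refer to the random solution of \eqref{pv}. We write $\av{\cdot}$ for the mean under the product measure $\mu_t:=f_t^{\otimes N}$, and often omit the time.
\item $\chi$ is a smooth nonincreasing function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.
\item The sequence $(\alpha_N)$ is bounded. Constants may depend on $b$, $f_0$, $T$ and $\sup\alpha_N$. They never depend on $N$ or on $t\in[0,T]$.
\end{itemize}

\subsubsection{Assumptions}
The first assumption is in force throughout the paper.

\begin{assumption}\label{ass:data}
The density $f_0$ is a smooth positive probability density on $\mathcal Z$, and $z_1(0),\dots,z_N(0)$ are independent with law $f_0$.
\end{assumption}

\begin{assumption}\label{ass:b}
There exists $\beta\in(0,1]$ such that $\int_{\T}|\nabla b|^{-\beta}<\infty$.
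\end{assumption}

Assumption~\ref{ass:b} holds for all Morse functions, which form an open dense set of depths, and for all non-constant real-analytic functions.

\subsection{Main results and plan of the paper}

Let $\overline q_i$ be the mean-field characteristic, defined by $\dot{\overline q}_i=U(t,\overline q_i,\sigma_i)$ and $\overline q_i(0)=q_i(0)$.

\begin{theorem}\label{thm:MFL}
Consider either of the following regimes.
\begin{enumerate}
\item The depth satisfies Assumption~\ref{ass:b}, $0<\alpha_N\to\alpha\in[0,\infty)$, $\ln\alpha_N=o(\ln N)$, and $T>0$ is arbitrary.
\item The depth is $b=1$ and $T=T_0$, where $T_0>0$ depends only on $f_0$.
\end{enumerate}
Then the following statements hold as $N\to\infty$.
\begin{itemize}
\item[(a)] $\E\sup_{t\leq T}|q_1(t)-\overline q_1(t)|\to0$. Moreover, for every smooth $\psi$,
\begin{equation*}
X_N(t):=\frac1N\sum_{i=1}^N\psi(z_i(t))-\int\psi f_t
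\end{equation*}
tends to $0$ in probability, uniformly on $[0,T]$.
\item[(b)] If $t\leq T$ and $m=o(N/\ln N)$, the total variation distance between the law of $(z_1(t),\dots,z_m(t))$ and $f_t^{\otimes m}$ tends to $0$.
\item[(c)] For $t\leq T$, $\sqrt NX_N(t)$ converges in law to a centred Gaussian variable. Its variance is the variance under $f_0$ of $\psi_0$, where $(\psi_s)$ solves the dual linearised equation \eqref{dual} with the limit parameter.
\end{itemize}
In regime $(1)$ with $\alpha>0$, more is true. The variables
\begin{equation*}
\sqrt{N/\ln N}\,\sup_{t\leq T}|q_1(t)-\overline q_1(t)|
\end{equation*}
are tight, \textup{(b)} holds for $m=o(N)$, and the law of $Z_N(t)$ is contiguous to the product law: $\mu_t(B_N)\to0$ implies $\P(Z_N(t)\in B_N)\to0$.
\end{theorem}

By Lemma~\ref{lem:limit}, $f$ converges to the solution of \eqref{lake} with parameter $\alpha$, which is thus the mean-field limit.

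Theorem~\ref{thm:MFL} follows from a bound on the quantity
\begin{equation*}
W(t):=\sum_{i=1}^N\big(\phi_0(z_i(0))-\phi_t(z_i(t))\big).
\end{equation*}
It is the logarithm of the likelihood ratio, that is, of the density of the law of $Z_N(t)$ with respect to $\mu_t$, evaluated at $Z_N(t)$.

\begin{theorem}\label{thm:W}
\begin{enumerate}
\item Under Assumption~\ref{ass:b}, there is $\delta\in(0,\frac14)$, and for every $T$ there is $C$, such that
\begin{equation*}
\P\Big(\sup_{t\leq T}W(t)\geq\lambda\Big)\leq Ce^{-\lambda/C}\quad\text{if}\quad C\ln(2+\alpha_N^{-1})\leq\lambda\leq\delta\ln N.
\end{equation*}
\item If $b=1$, there is $T_0>0$ such that $\P\big(\sup_{t\leq T_0}W(t)\geq\frac1{100}\ln N\big)\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof for regime (1) is unchanged, with uniform constants, if $K_b$ and $K$ are multiplied by a factor in $[0,1]$. After the change of time $t\mapsto t/\alpha_N$, it therefore covers the regime $\alpha_N\to\infty$ of \cite{Menard}. The limit is then $\partial_t\rho_\pm\pm\div(V\rho_\pm)=0$.
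\end{remark}

\begin{remark}
We do not obtain arbitrary times for a flat bottom. We also take \eqref{pv} as our starting point, and do not derive it from the fluid equations.
\end{remark}

The derivative of $W$ is the quantity whose mean is estimated in \cite{JW}. Following a density along a Hamiltonian flow, and correcting it by a normal form, is familiar from quasi-invariance results such as \cite{Tzvetkov}. The averaging used in Section~\ref{sec:5} is a first order analogue of the kinetic effect of \cite{DJ}. There is no velocity variable here, and the relative motion comes from the topography.

The paper is organised in the following way.
\begin{itemize}
\item Section~\ref{sec:2} describes the kernel and the solutions of \eqref{lake}.
\item Section~\ref{sec:3} shows that estimates under $\mu_t$ apply to the vortices as long as $W$ is bounded.
\item Section~\ref{sec:4} reduces the growth of $W$ to the contribution of close opposite pairs.
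\item Sections~\ref{sec:5} and \ref{sec:6} bound this contribution over a sloping and a flat bottom.
\item Section~\ref{sec:7} proves the two theorems.
\end{itemize}

\section{Velocity reconstruction}\label{sec:2}

Let $\mathcal L:=-\div(b^{-1}\nabla\,\cdot)$. Its Green function $g_b$ is defined by $\mathcal Lg_b(\cdot,y)=\delta_y-b$ and $\int g_b(\cdot,y)b=0$. It is symmetric, and smooth off the diagonal. We set
\begin{equation*}
K_b(x,y):=-\frac1{b(x)}\nabla_x^\bot g_b(x,y),
\end{equation*}
so that $u(x)=\int K_b(x,y)\omega(y)\dd y$ in \eqref{lake}.

\begin{lemma}\label{lem:kernel}
We have $\div_x(bK_b)=0$ in the sense of distributions, and
\begin{equation}\label{kernel}
|K_b(x,y)-K(x-y)|\leq C\ln\frac2{|x-y|}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from the definition. For the second we use the decomposition of \cite{DVS,Menard}. Let $-\Delta g=\delta_0-1$ and write
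\begin{equation*}
g_b(x,y)=\sqrt{b(x)b(y)}\,g(x-y)+S_b(x,y).
\end{equation*}
Since $\mathcal L(\sqrt b\,v)=-b^{-1/2}\Delta v+v\Delta b^{-1/2}$, the function $\mathcal LS_b(\cdot,y)$ is bounded by $C\ln(2/|\cdot-y|)$. It is thus bounded in $L^4$, uniformly in $y$. By elliptic regularity $\nabla_xS_b$ is bounded. As $\nabla^\bot g+K$ is bounded and $b$ is Lipschitz, \eqref{kernel} follows.
\end{proof}

\begin{lemma}\label{lem:limit}
System \eqref{lake} has a unique global smooth solution with datum $f_0$. On $[0,T]$, the functions $u$ and $\ln\rho_\pm$ are bounded with all their derivatives, locally uniformly in $\alpha\geq0$. They depend continuously on $\alpha$ in every $\mathcal C^m$.
\end{lemma}

\begin{proof}
The functions $\rho_\pm/b$ are transported by $u\pm\alpha V$, so they keep their initial upper and lower bounds. Writing $u=-b^{-1}\nabla^\bot\Psi$, we have
\begin{equation*}
-\Delta\Psi=b\curl u-b^{-1}\nabla b\cdot\nabla\Psi,\qquad \norm{\nabla\Psi}_{\mathcal C^{0,1/2}}\leq C\norm\omega_\infty.
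\end{equation*}
Hence $u$ obeys the same estimates as for a constant depth:
\begin{gather*}
\norm u_{\mathcal C^{m+1,1/2}}\leq C_m\norm\omega_{\mathcal C^{m,1/2}},\\
\norm{\nabla u}_\infty\leq C(1+\norm\omega_\infty)\ln(e+\norm\omega_{\mathcal C^{0,1/2}}).
\end{gather*}
Since $V$ is a fixed smooth field, the classical proof of global regularity for the planar Euler equations \cite[Chapter~4]{MB} applies to the pair $(\rho_+,\rho_-)$. An $L^2$ estimate on the difference of two solutions, followed by interpolation, gives uniqueness and continuity in $\alpha$.
\end{proof}

In particular $f_t$ is comparable to the Lebesgue measure, which we use without further comment.

\section{Point vortices}\label{sec:3}

\begin{proposition}\label{prop:pv}
Almost surely, \eqref{pv} has a global solution without collisions. For every measurable $\Psi\geq0$, every $t$ and every $\lambda$,
\begin{equation}\label{transfer}
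\E\big[\Psi(Z_N(t))\one_{W(t)\leq\lambda}\big]\leq e^\lambda\int\Psi\dd\mu_t.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:kernel} and $\div(bV)=0$, the flow preserves the measure $\prod_ib(q_i)\dd q_i$ up to the first collision time $T_c$. We exclude collisions as in \cite{DP}. Let $\Theta:=\sum_{i\neq j}\ln(2/d_{ij})$. Since $r\cdot K(r)=0$, \eqref{kernel} gives
\begin{equation*}
|\dot\Theta|\leq C\sum_{i\neq j}\frac1{d_{ij}}\Big(\ln\frac2{d_{ij}}+\sum_{m\neq i,j}\frac1{d_{im}}\Big).
\end{equation*}
The right-hand side is integrable on $(\T)^N$. Thus $\E\int_0^{\min(T,T_c)}|\dot\Theta|<\infty$ for all $T$, and $T_c=\infty$ almost surely.

With respect to the invariant measure, the initial law has density
\begin{equation*}
\exp\sum_i\phi_0(z_i(0))=e^{W(t)}\exp\sum_i\phi_t(z_i(t)).
\end{equation*}
Changing variables by the flow gives \eqref{transfer}.
\end{proof}

\section{Time derivative of the likelihood ratio}\label{sec:4}

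For a kernel $H$ on $\mathcal Z^2$ we define
\begin{gather*}
\Pi H(z,z'):=H(z,z')-\int H(z,\cdot)f-\int H(\cdot,z')f+\iint Hf^{\otimes2},\\
\U[H]:=\frac1N\sum_{i\neq j}\Pi H(z_i,z_j).
\end{gather*}
The statistic $\U[H]$ depends only on the symmetric part of $H$. We also set
\begin{equation*}
F(z,z'):=\sigma'K_b(x,x')-u(x),\qquad h(z,z'):=-\nabla\phi(z)\cdot F(z,z').
\end{equation*}
The velocity of a vortex differs from the mean-field velocity by
\begin{equation}\label{xi}
\xi_i:=\dot q_i-U(z_i)=\frac1N\sum_{j\neq i}F(z_i,z_j)-\frac{u(q_i)}N.
\end{equation}
We have $\int F(z,\cdot)f=0$. Since $\div_x(bF)=0$, we also have, for smooth $\psi$,
\begin{equation}\label{ipp}
\int\nabla\psi(z)\cdot F(z,z')f(z)\dd z=\int\psi(z)h(z,z')f(z)\dd z.
\end{equation}
Taking $\psi=1$, we find that $\Pi h=h$. As $\partial_t\phi+U\cdot\nabla\phi=0$, it follows that
\begin{equation}\label{Wdot}
\dot W=-\sum_i\nabla\phi(z_i)\cdot\xi_i=\U[h]+\frac1N\sum_iu(q_i)\cdot\nabla\phi(z_i).
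\end{equation}

Let $\norm H_p$ be the norm in $L^p(f^{\otimes2})$ and $\norm H_{\rm op}$ the operator norm on $L^2(f)$. Let $\norm H_{\infty,2}$ be the supremum over $z$ of the $L^2(f)$ norms of $H(z,\cdot)$ and $H(\cdot,z)$. The triangle inequality and orthogonality give
\begin{equation}\label{L1L2}
\av{|\U[H]|}\leq4N\norm H_1,\qquad\av{\U[H]^2}\leq2\norm H_2^2.
\end{equation}
We use the inequality of Giné, Lata{\l}a and Zinn \cite[Theorem~3.3]{GLZ}; see \cite[Theorem~3.4]{HR} for the undecoupled form stated here. Note that $\Pi$ multiplies each of the norms by at most $4$.

\begin{lemma}\label{lem:GLZ}
There is a universal $C$ such that, for bounded $H$ and $y\geq1$,
\begin{equation*}
|\U[H]|\leq C\Big(\sqrt y\,\norm H_2+y\norm H_{\rm op}+\frac{y^{3/2}}{\sqrt N}\norm H_{\infty,2}+\frac{y^2}N\norm H_\infty\Big)
\end{equation*}
outside a set of $\mu_t$-measure at most $Ce^{-y}$.
\end{lemma}

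Let $A(t,x):=\nabla\phi_t(x,+)+\nabla\phi_t(x,-)$. For $0<d\leq\frac14$, the opposite pairs at distance less than $d$ contribute to \eqref{Wdot} through the kernel
\begin{equation*}
h^d(z,z'):=\one_{\sigma=+,\sigma'=-}\,A(x)\cdot K(x-x')\,\chi(|x-x'|/d).
\end{equation*}
The next proposition bounds all the other contributions.

\begin{proposition}\label{prop:reduction}
There is $C_0$ such that, if $\ln(2/d)\leq y\leq\min(\sqrt N,Nd)$, then
\begin{equation*}
\dot W\leq\U[h^d]+C_0y+\Xi,
\end{equation*}
where $\Xi\geq0$ is a function of $(t,Z_N)$ with $\av\Xi\leq C(e^{-y/3}+e^{-1/(2d)})$.
\end{proposition}

\begin{proof}
Let $r=x-x'$. By \eqref{kernel},
\begin{equation*}
h(z,z')+h(z',z)=\big(\sigma\nabla\phi(z')-\sigma'\nabla\phi(z)\big)\cdot K(r)+O(\ln(2/|r|)).
\end{equation*}
The first term on the right is bounded if $\sigma=\sigma'$. It equals $A(x)\cdot K(r)+O(1)$ if $(\sigma,\sigma')=(+,-)$. So the symmetric part of $h-h^d$ is bounded by $C/(|r|+d)+C\ln(2/|r|)$. Split it as $H+H'$, according to whether $|r|\geq e^{-1/d}$ or not. Then
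\begin{equation*}
|H|\leq\frac C{|r|+d},\qquad\norm{H'}_2\leq Ce^{-1/(2d)}.
\end{equation*}
Thus $\norm H_2+\norm H_{\infty,2}\leq C\sqrt y$ and $\norm H_\infty\leq C/d$, while $\norm H_{\rm op}\leq C$ by Schur's test. Lemma~\ref{lem:GLZ} gives $\mu_t(|\U[H]|>Cy)\leq Ce^{-y}$. By \eqref{L1L2} and the Cauchy--Schwarz inequality,
\begin{equation*}
\av{(|\U[H]|-Cy)_+}\leq C\sqrt y\,e^{-y/2}.
\end{equation*}
The last term of \eqref{Wdot} is bounded, so we can take $\Xi:=(|\U[H]|-Cy)_++|\U[H']|$.
\end{proof}

\section{Dipoles over a sloping bottom}\label{sec:5}

In this section $b$ satisfies Assumption~\ref{ass:b}. Let $h_k:=h^{2^{-k}}-h^{2^{-k-1}}$. We only have $\norm{h_k}_2\leq C$, which cannot be summed over the scales. However, two close opposite vortices have relative velocity approximately
\begin{equation*}
w(x):=2\alpha_NV(x),
\end{equation*}
however small their distance, because the singular velocities that they induce on each other are equal. We use this to write $\U[h_k]$ as a time derivative, up to a small error.

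\begin{proposition}\label{prop:main}
Let $\delta_1:=\beta/400$. Let $k\geq2$ satisfy $2^{-k/20}\leq\alpha_N$ and $2^k\leq N^2$. There are functions $\Gamma_k$ and $\mathcal R_k$ of $(t,Z_N)$, with $\Gamma_k$ smooth, such that along \eqref{pv}
\begin{equation}\label{normalform}
\U[h_k]=-\frac{\dd}{\dd t}\Gamma_k+\mathcal R_k,
\end{equation}
and
\begin{equation}\label{negligible}
\av{(|\Gamma_k|-k^{-2})_+}+\av{(|\mathcal R_k|-k^{-2})_+}\leq\epsilon_k:=C\big(\exp(-2^{\delta_1k})+N^{-\delta_1}\big).
\end{equation}
\end{proposition}

\begin{proof}
Set $d:=2^{-k}$, $\theta:=d^{9/10}$ and $c:=\beta/40$. The function
\begin{equation*}
K_d(r):=K(r)\big(\chi(|r|/d)-\chi(2|r|/d)\big)
\end{equation*}
is smooth on $\T$ and supported in $|r|\leq d$, with $|K_d|+d|\nabla K_d|\leq C/d$. Define
\begin{gather*}
\mathfrak g(t,x,r):=\int_0^\theta\Big(1-\frac s\theta\Big)A(t,x)\cdot K_d(r+sw(x))\dd s,\\
G(t,z,z'):=\one_{\sigma=+,\sigma'=-}\,\mathfrak g(t,x,x-x'),\qquad\Gamma_k:=\U[G].
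\end{gather*}
The function $\mathfrak g$ is supported in $|r|\leq C\theta$. By Minkowski's inequality, uniformly in $(t,x)$,
\begin{equation}\label{gbounds}
\norm{\mathfrak g}_{L^2_r}+\norm{\partial_t\mathfrak g}_{L^2_r}\leq C\theta,\quad
\norm{\nabla_x\mathfrak g}_{L^2_r}\leq C\frac{\theta^2}d,\quad
\norm{\nabla_r\mathfrak g}_{L^2_r}\leq C\frac\theta d.
\end{equation}
The same bounds hold in $L^\infty$ with an additional factor $1/d$.

Let $\mathcal D:=\partial_t+U(z)\cdot\nabla_x+U(z')\cdot\nabla_{x'}$ and $H_1:=\mathcal DG+h_k$. Since $\partial_tf+\div(Uf)=0$, the operator $\mathcal D$ commutes with $\Pi$. Set
\begin{equation*}
G^s(z,z'):=G(z,z')+G(z',z),\qquad B:=\nabla_x\Pi G^s.
\end{equation*}
Then $\int B(z,\cdot)f=0$ and
\begin{equation*}
\frac{\dd}{\dd t}\Gamma_k=\U[\mathcal DG]+\frac1N\sum_{i\neq j}\xi_i\cdot B(z_i,z_j).
\end{equation*}
Inserting \eqref{xi}, we obtain \eqref{normalform} with $\mathcal R_k=\U[H_1]+T_2+T_3$, where
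\begin{align*}
T_2&:=\frac1{N^2}\sum_{i\neq j}\big(F(z_i,z_j)-u(q_i)\big)\cdot B(z_i,z_j),\\
T_3&:=\frac1{N^2}\sum_{i,j,l\text{ distinct}}B(z_i,z_j)\cdot F(z_i,z_l).
\end{align*}
We study the three terms in turn.

\begin{claim}\label{cl:1}
We have $\norm{H_1}_2\leq Cd^c$ and $\norm{H_1}_\infty\leq C/d$.
\end{claim}

\begin{proof}[Proof of the claim]
Integration by parts in $s$ gives
\begin{equation*}
w\cdot\nabla_r\mathfrak g+A\cdot K_d(r)=\frac1\theta\int_0^\theta A\cdot K_d(r+sw)\dd s=:\mathfrak m(t,x,r).
\end{equation*}
We have $\int|\mathfrak m|\dd r\leq Cd$. The point $r+sw$, $0\leq s\leq\theta$, spends a time at most $Cd/|w|$ in the support of $K_d$. Therefore $|\mathfrak m|\leq Cd^{-1}\min(1,d/(\theta|w|))$. Since $\alpha_N\geq d^{1/20}$, Assumption~\ref{ass:b} yields
\begin{equation*}
\iint|\mathfrak m|^2\dd r\dd x\leq C\int\Big(\frac{d^{1/10}}{\alpha_N|\nabla b|}\Big)^\beta\dd x\leq Cd^{\beta/20}.
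\end{equation*}
Next, $U(x,+)-U(x',-)=w(x)+O(|r|)$. For $(\sigma,\sigma')=(+,-)$ we thus have
\begin{equation*}
|H_1-\mathfrak m|\leq|\partial_t\mathfrak g|+C|\nabla_x\mathfrak g|+C\theta|\nabla_r\mathfrak g|,
\end{equation*}
and $H_1=0$ for the other signs. By \eqref{gbounds}, the right-hand side is $O(d^{4/5})$ in $L^2$ and $O(d^{-1/5})$ in $L^\infty$.
\end{proof}

\begin{claim}\label{cl:2}
We have $\av{|T_2|}\leq Cd^{1/2}$ and $\av{|T_2-\av{T_2}|}\leq Cd^{-2}\sqrt{\ln N/N}$.
\end{claim}

\begin{proof}[Proof of the claim]
Write $T_2=N^{-2}\sum_{i<j}D(z_i,z_j)$ with $D$ symmetric. According to the sign of $\sigma$, the function $\int G^s(z,\cdot)f$ equals
\begin{equation*}
\int\mathfrak g(x,r)\rho_-(x-r)\dd r\qquad\text{or}\qquad\int\mathfrak g(x+r,r)\rho_+(x+r)\dd r.
\end{equation*}
Its gradient is at most $C\theta^2(\norm{\mathfrak g}_\infty+\norm{\nabla_x\mathfrak g}_\infty)\leq Cd$. Replacing $B$ by $\nabla_xG^s$ therefore changes $D$ by at most $Cd/|r|$.

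After this replacement only opposite signs contribute. For $(\sigma,\sigma')=(+,-)$ we obtain
\begin{equation*}
\big(F(z,z')-u(x)\big)\cdot(\nabla_x\mathfrak g+\nabla_r\mathfrak g)-\big(F(z',z)-u(x')\big)\cdot\nabla_r\mathfrak g.
\end{equation*}
By \eqref{kernel}, both $F(z,z')$ and $F(z',z)$ equal $-K(r)+O(\ln(2/|r|))$. The terms $K\cdot\nabla_r\mathfrak g$ cancel, so that
\begin{equation*}
|D|\leq C\frac{d+|\nabla_x\mathfrak g|}{|r|}+C|\nabla_r\mathfrak g|\ln\frac2{|r|}.
\end{equation*}
Using \eqref{gbounds} and the support of $\mathfrak g$, we get
\begin{equation*}
\norm D_1\leq C\Big(d+\frac{\theta^3}{d^2}+\frac{\theta^2}d\ln\frac2\theta\Big)\leq Cd^{1/2}.
\end{equation*}
We also have $|D|\leq Cd^{-2}/|r|$. The pairs with $|r|<1/N$ contribute at most $Cd^{-2}/N$ to $T_2$ in $L^1(\mu_t)$. The contribution of the other pairs has variance at most $Cd^{-4}\ln N/N$.
\end{proof}

\begin{claim}\label{cl:3}
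We have $T_3=\frac{N-2}N\U[H_2]+T_3'$, where $\norm{H_2}_2\leq C\theta$, $\norm{H_2}_\infty\leq C/d$ and $\av{|T_3'|}\leq CN^{-1/4}$.
\end{claim}

\begin{proof}[Proof of the claim]
Using \eqref{ipp}, we define
\begin{equation*}
H_2(z',z''):=\int B(z,z')\cdot F(z,z'')f(z)\dd z=\int\Pi G^s(z,z')h(z,z'')f(z)\dd z.
\end{equation*}
Then $\Pi H_2=H_2$. Since $|h(z,z'')|\leq C/|x-x''|$, the operator with kernel $h$ is bounded on $L^2$ and on $L^\infty$. The bounds on $H_2$ follow from \eqref{gbounds}.

The remainder $T_3'$ is obtained from $T_3$ by subtracting from each summand its mean in $z_i$. It is linear in $F$. Write $F=F^1+F^2$, where $F^1$ is $F\one_{|x-x'|\geq N^{-2}}$ minus its mean in $z'$. Uniformly in $z$,
\begin{equation*}
\norm{F^1(z,\cdot)}_{L^2}\leq C\sqrt{\ln N},\qquad\norm{F^2(z,\cdot)}_{L^1}\leq CN^{-2}.
\end{equation*}
The summands built with $F^1$ are centred in each of their three variables. Two of them are therefore orthogonal unless they have the same set of indices. Bounding the summands built with $F^2$ in $L^1$, we get
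\begin{equation*}
\av{|T_3'|}\leq C\big(N^{-1/2}\sqrt{\ln N}+N^{-1}\big)\norm B_2.
\end{equation*}
Finally $\norm B_2\leq C\theta/d=Cd^{-1/10}\leq CN^{1/5}$.
\end{proof}

We can now prove \eqref{negligible}. Each $H\in\{G,H_1,H_2\}$ satisfies $\norm H_2\leq Cd^c$ and $\norm H_\infty\leq C/d$. By \eqref{L1L2} and the three claims,
\begin{equation*}
\av{|\Gamma_k|+|\mathcal R_k|}\leq C(d^c+N^{-1/4}).
\end{equation*}
This is enough if $d\leq N^{-1/10}$, or if $k$ is bounded.

Assume that $d>N^{-1/10}$ and that $k$ is large. Apply Lemma~\ref{lem:GLZ} with $y=d^{-c/2}$. Since $\norm H_{\rm op}\leq\norm H_2$ and $N^{-1/2}\leq d^5$, we have $|\U[H]|\leq Cd^{c/2}\leq k^{-2}/3$ outside a set of measure $Ce^{-y}$. By \eqref{L1L2} and the Cauchy--Schwarz inequality,
\begin{equation*}
\av{(|\U[H]|-k^{-2}/3)_+}\leq Ce^{-y/2}\leq C\exp(-2^{\delta_1k}).
\end{equation*}
By Claim~\ref{cl:2}, $|\av{T_2}|\leq k^{-2}/3$ and $\av{|T_2-\av{T_2}|}\leq CN^{-1/4}$. Together with the bound on $T_3'$, this gives \eqref{negligible}.
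\end{proof}

\begin{corollary}\label{cor:slope}
Let $\lambda\geq0$, and let $\tau\leq T$ be a random time such that $W\leq\lambda$ on $[0,\tau]$. Let $k_0$ satisfy the hypotheses of Proposition~\ref{prop:main}, and set $d=2^{-k_0}$. Then
\begin{equation*}
\E\Big(\Big|\int_0^\tau\U[h^d]\dd t\Big|-(4+T)\Big)_+\leq Ce^\lambda\Big(\exp\big(-\tfrac142^{\delta_1k_0}\big)+N^{-\delta_1/3}\Big).
\end{equation*}
\end{corollary}

\begin{proof}
Let $k_0\leq k\leq k_1:=\lfloor2\log_2N\rfloor$. By \eqref{normalform}, the time derivative of $(|\Gamma_k|-2k^{-2})_+$ is at most
\begin{equation*}
\one_{|\Gamma_k|\geq2k^{-2}}\big(|\U[h_k]|+1\big)+(|\mathcal R_k|-k^{-2})_+.
\end{equation*}
We have $\mu_t(|\Gamma_k|\geq2k^{-2})\leq k^2\epsilon_k$ and $\av{\U[h_k]^2}\leq C$, so this expression has mean at most $Ck\sqrt{\epsilon_k}$. Using \eqref{transfer}, and \eqref{negligible} at $t=0$, we obtain
\begin{equation*}
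\E\sup_{t\leq\tau}(|\Gamma_k|-2k^{-2})_+\leq Ce^\lambda k\sqrt{\epsilon_k}.
\end{equation*}
Integrating \eqref{normalform}, and using \eqref{transfer} again for $\mathcal R_k$, we find
\begin{equation*}
\E\Big(\Big|\int_0^\tau\U[h_k]\dd t\Big|-(4+T)k^{-2}\Big)_+\leq Ce^\lambda k\sqrt{\epsilon_k}.
\end{equation*}
We sum over $k$, noting that $\sum_{k\geq2}k^{-2}<1$. The remaining kernel $h^{2^{-k_1-1}}$ has $L^1$ norm at most $CN^{-2}$. By \eqref{L1L2} and \eqref{transfer}, it contributes at most $Ce^\lambda/N$.
\end{proof}

\section{Dipoles over a flat bottom}\label{sec:6}

In this section $b=1$, $T=1$ and $N$ is large. Nothing separates the dipoles now. We show instead that very fast ones are not created. A dipole may exchange one of its vortices with a third one \cite{Aref}, so we need a measure of its size which survives such an exchange.

\begin{proposition}\label{prop:flat}
Let $d:=\ln N/N$. Let $\tau$ be the first time at which $W=\frac1{100}\ln N$, with $\tau=1$ if there is no such time in $[0,1]$. There is $C_1$ such that, with probability tending to $1$,
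\begin{equation*}
\int_0^t|\U[h^d]|\dd s\leq C_1(t\ln N+1)\qquad\text{for all }t\leq\tau.
\end{equation*}
\end{proposition}

\begin{proof}
Call a function $\Psi(t,Z_N)\geq0$ \emph{negligible} if $\av\Psi\leq CN^{-1/50}$. By \eqref{transfer}, $\int_0^\tau\Psi\dd t$ then tends to $0$ in probability. Set
\begin{equation*}
L:=\ln\ln N,\qquad a:=\tfrac13\ln L,\qquad R:=N^{-1/10},\qquad\eta:=N^{-1/20}.
\end{equation*}
A \emph{dipole} is a pair $(i,j)$ with $\sigma_i=+$, $\sigma_j=-$ and $d_{ij}\leq1/N$. Under $\mu_t$ the mean number of dipoles is bounded.

The centring terms in $\U[h^d]$ are at most $CNd$. With
\begin{equation*}
\nu_{ij}:=\frac{\one_{1/(NL)\leq d_{ij}\leq d}}{Nd_{ij}},
\end{equation*}
we therefore have
\begin{equation}\label{flatsplit}
|\U[h^d]|\leq C\ln N+C\sum_{j<i}\nu_{ij}+C\sum_{\text{dipoles}}\frac{\one_{d_{ij}<1/(NL)}}{Nd_{ij}}.
\end{equation}

\begin{claim}\label{cl:slow}
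For $C$ large enough, $\big(\sum_{j<i}\nu_{ij}-C\ln N\big)_+$ is negligible.
\end{claim}

\begin{proof}[Proof of the claim]
Let $Y:=\sum_i\max_{j<i}\nu_{ij}$. For fixed $z_j$,
\begin{equation*}
\int(e^{\nu_{ij}}-1)f(z_i)\dd z_i\leq C\Big(\frac dN+\frac{e^L}{N^2}\Big)\leq C\frac{\ln N}{N^2}.
\end{equation*}
Integrating successively in $z_N,\dots,z_1$ gives $\av{e^Y}\leq(1+C\ln N/N)^N\leq N^C$. Hence $\av{(Y-(C+1)\ln N)_+}\leq1/N$.

The difference $\sum_{j<i}\nu_{ij}-Y$ is at most $L$ times the number of triples of distinct indices with $d_{ij},d_{il}\leq d$. Its mean is at most $CLN^3d^4\leq CN^{-1/2}$.
\end{proof}

It remains to control the last sum in \eqref{flatsplit}. Define the radial function
\begin{equation*}
\ell(r):=\int_{|r|}^\infty\chi(s/R)\frac{\dd s}s,
\end{equation*}
and write $\ell_{mn}:=\ell(q_m-q_n)$ and $K^R:=-\nabla^\bot\ell/(2\pi)$. The function $\ell$ vanishes for $|r|\geq R$, and
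\begin{equation}\label{ell}
|\nabla\ell(r)|\leq\frac1{|r|},\qquad|\nabla\ell(r)-\nabla\ell(r')|\leq C\frac{|r-r'|}{|r||r'|}.
\end{equation}
The kernel $\widetilde K:=-\nabla^\bot g-K^R$ is smooth and odd, so \eqref{pv} reads
\begin{equation}\label{twoscale}
\dot q_i=v(q_i)+\frac1N\sum_{j\neq i}\sigma_jK^R(q_i-q_j),\qquad v:=\frac1N\sum_j\sigma_j\widetilde K(\cdot-q_j).
\end{equation}

Let $\Lambda:=\norm{\nabla v}_\infty$. The field $\nabla\av v=\widetilde K*\nabla\omega$ is bounded. By independence,
\begin{equation*}
\av{\norm{v-\av v}_{H^3}^2}\leq N^{-1}\norm{\widetilde K}_{H^3}^2\leq CN^{-1}R^{-6}=CN^{-2/5}.
\end{equation*}
Hence $(\Lambda-C_2)_+$ is negligible for some $C_2$. Modifying three vortices changes $\Lambda$ by at most $CR^{-2}/N$. So the conditional mean of $\Lambda^2$, given any three vortices, is bounded.

For distinct indices, and for a set $S$ of indices containing $i$, define
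\begin{equation*}
s_{ijm}:=\frac{d_{ij}}{d_{im}d_{jm}},\qquad\zeta_i^S:=\sum_{m\notin S}\frac{\one_{d_{im}\leq2R}}{Nd_{im}}.
\end{equation*}
The integral of $s_{ijm}$ in $q_m$ is at most $Cd_{ij}\ln(2/d_{ij})$. Direct integration thus gives
\begin{equation}\label{means}
\Big\langle\sum_{\text{dipoles}}\ \sum_{m\neq i,j}s_{ijm}\Big\rangle\leq C\ln N,\qquad\av{\zeta_i^S\,\big|\,(z_n)_{n\in S}}\leq CR.
\end{equation}
We call a dipole $(i,j)$ \emph{isolated} if $\zeta_i^{\{i,j\}}\leq\eta$, and \emph{regular} if $\zeta_i^{\{i,j,l\}}\leq\eta$ for some third index $l$. Since $R/\eta=\eta$, Markov's inequality gives two bounds:
\begin{itemize}
\item Given $z_i,z_j$, the dipole fails to be isolated with probability at most $C\eta$.
\item Given $z_i,z_j$ and any third vortex, it fails to be regular with probability at most $C\eta$.
\end{itemize}
If $\zeta_i^S\leq\eta$, every vortex outside $S$ is at distance at least $1/(N\eta)$ from $q_i$. In that case
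\begin{equation}\label{farsum}
\sum_{m\notin S}|\ell(q-q_m)-\ell_{im}|\leq C\eta\qquad\text{whenever }|q-q_i|\leq2/N.
\end{equation}

We measure the tightness of a dipole by an energy which includes its interaction with all the other vortices:
\begin{equation*}
e_{ij}:=\ln\frac1{Nd_{ij}}-\sum_{m\neq i,j}\sigma_m(\ell_{im}-\ell_{jm}).
\end{equation*}

\begin{claim}\label{cl:energy}
There is a negligible $\Upsilon$ such that every dipole satisfies $|\dot e_{ij}|\leq\Lambda+\Upsilon$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\mathcal H:=\sum_{m<n}\sigma_m\sigma_n\ell_{mn}$. The short-range velocity of the vortex $n$ in \eqref{twoscale} is $-\sigma_n\nabla_{q_n}^\bot\mathcal H/(2\pi N)$. Up to a constant, $\mathcal H=-e_{ij}+\mathcal H'$, where $\mathcal H'$ is the sum over the pairs containing neither $i$ nor $j$.

Since $\nabla_{q_n}e_{ij}\cdot\nabla^\bot_{q_n}e_{ij}=0$ for each $n$, only $\mathcal H'$ contributes to $\dot e_{ij}$. In other words, all the three-body terms cancel. By \eqref{ell}, the contribution of $\mathcal H'$ is at most $C\sum_ms_{ijm}\zeta_m^{\{i,j,m\}}$.

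Write $v_n=v(q_n)$ and $\nabla\ell_{mn}=\nabla\ell(q_m-q_n)$. The contribution of $v$ is
\begin{equation*}
(v_i-v_j)\cdot\nabla\ell_{ij}-\sum_{m\neq i,j}\sigma_m\big[(v_i-v_j)\cdot\nabla\ell_{im}+(v_j-v_m)\cdot(\nabla\ell_{im}-\nabla\ell_{jm})\big].
\end{equation*}
By \eqref{ell}, it is bounded by $\Lambda+C\Lambda\zeta_i^{\{i,j\}}$. We take
\begin{equation*}
\Upsilon:=C\sum_{\text{dipoles}}\Big(\Lambda\zeta_i^{\{i,j\}}+\sum_{m\neq i,j}s_{ijm}\zeta_m^{\{i,j,m\}}\Big).
\end{equation*}
By \eqref{means} and the conditional bound on $\Lambda$, $\av\Upsilon\leq CR\ln N$.
\end{proof}

Let $\Phi(s):=\min((s-a)_+,a)$ and
\begin{equation*}
M:=\max_{\text{dipoles}}\chi(Nd_{ij})\Phi(e_{ij}),
\end{equation*}
with $M=0$ if there is no dipole. This is a Lipschitz function of time along each solution without collisions.

\begin{claim}\label{cl:M}
There is a negligible $\Upsilon'$ such that $\dot M\leq\Lambda+\Upsilon'$ for almost every $t$.
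\end{claim}

\begin{proof}[Proof of the claim]
We may assume that $M>0$. For almost every such time, $\dot M$ is the derivative of a maximising term, say that of $(i,j)$. By Claim~\ref{cl:energy},
\begin{equation}\label{Mdot}
\dot M\leq\Lambda+\Upsilon+|\chi'(Nd_{ij})|\Phi(e_{ij})\,N|\dot d_{ij}|.
\end{equation}
The vortices $i$ and $j$ induce the same velocity on each other, so \eqref{ell} gives
\begin{equation*}
N|\dot d_{ij}|\leq\Lambda+C\sum_{m\neq i,j}s_{ijm}.
\end{equation*}
We always have $|\chi'|\Phi\leq Ca$. Let us show that, if the maximising dipole is regular, then
\begin{equation}\label{exchange}
|\chi'(Nd_{ij})|\Phi(e_{ij})\leq C\sqrt{a\eta}.
\end{equation}

We may assume that $Nd_{ij}\geq\frac12$. Let $l$ be the index in the definition of regularity. Since $e_{ij}>a$, \eqref{farsum} implies
\begin{equation*}
\sigma_l(\ell_{jl}-\ell_{il})\geq a-\ln2-C\eta\geq\ln3.
\end{equation*}
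Suppose that $\sigma_l=+$. Then $d_{il}\geq3d_{jl}$, and so $d_{jl}\leq d_{ij}/2$. Thus $(l,j)$ is a dipole with $\chi(Nd_{lj})=1$. The terms internal to $\{i,j,l\}$ are the same in $e_{lj}$ and in $e_{ij}$. By \eqref{farsum},
\begin{equation*}
|e_{lj}-e_{ij}|=\Big|\sum_{m\neq i,j,l}\sigma_m(\ell_{im}-\ell_{lm})\Big|\leq C\eta.
\end{equation*}
If $\sigma_l=-$, the same conclusions hold for the dipole $(i,l)$. In both cases the maximality of $(i,j)$ gives
\begin{equation*}
\big(1-\chi(Nd_{ij})\big)\Phi(e_{ij})\leq C\eta.
\end{equation*}
The function $1-\chi$ is nonnegative with bounded second derivative, so $|\chi'|\leq C\sqrt{1-\chi}$. Since $\Phi\leq a$, \eqref{exchange} follows.

The last term of \eqref{Mdot} is therefore at most
\begin{equation*}
C\sum_{\text{dipoles}}\Big(\Lambda+\sum_{m\neq i,j}s_{ijm}\Big)\big(\sqrt{a\eta}+a\one_{(i,j)\text{ not regular}}\big).
\end{equation*}
For the terms with $s_{ijm}$, we condition on $z_i,z_j,z_m$ and use \eqref{means}. For the terms with $\Lambda$, we condition on $z_i,z_j$ and use the Cauchy--Schwarz inequality. The mean is at most $Ca\sqrt\eta\ln N\leq CN^{-1/50}$.
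\end{proof}

We now finish the proof. By \eqref{farsum}, an isolated dipole satisfies
\begin{equation*}
e_{ij}=-\ln(Nd_{ij})+O(\eta).
\end{equation*}
With probability at least $1-C\eta-Ce^{-2a}$, all the dipoles at time $0$ are isolated and satisfy $Nd_{ij}\geq e^{1-a}$. On this event $M(0)=0$. By Claim~\ref{cl:M}, with probability tending to $1$,
\begin{equation*}
M(t)\leq C_2+1<a\qquad\text{for all }t\leq\tau.
\end{equation*}

An isolated dipole with $d_{ij}<1/(NL)$ would have $e_{ij}\geq3a-C\eta\geq2a$, and would force $M=a$. So there is none up to time $\tau$, and the last sum in \eqref{flatsplit} is bounded by
\begin{equation*}
\sum_{\text{dipoles}}\frac{\one_{(i,j)\text{ not isolated}}}{Nd_{ij}}.
\end{equation*}
This function has mean at most $C\eta$, so it is negligible. The proposition follows from \eqref{flatsplit} and Claim~\ref{cl:slow}.
\end{proof}

\section{Mean-field limit}\label{sec:7}

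\begin{proof}[Proof of Theorem~\ref{thm:W}]
(1) Set $\delta:=\delta_1/6$, $\gamma:=24C_0$ and
\begin{equation*}
\lambda_0:=\lambda e^{-\gamma T},\qquad\lambda(t):=\lambda_0e^{\gamma t},\qquad k_0:=\lceil\lambda_0\rceil,\qquad d:=2^{-k_0}.
\end{equation*}
Choose the constant in the statement large. The constraints on $\lambda$ then force $\lambda_0$ and $N$ to be large, and give $2^{-k_0/20}\leq\alpha_N$ and $2^{k_0}\leq2N^\delta$. So Corollary~\ref{cor:slope} applies, and Proposition~\ref{prop:reduction} applies at time $t$ with $y=6\lambda(t)$.

Let $\tau$ be the first time at which $W(t)=\lambda(t)$, with $\tau=T$ if there is no such time in $[0,T]$. Integrating the bound of Proposition~\ref{prop:reduction}, we get
\begin{equation*}
W(\tau)\leq\tfrac14\lambda(\tau)+4+T+\mathcal E,
\end{equation*}
where
\begin{equation*}
\mathcal E:=\int_0^\tau\Xi\dd t+\Big(\Big|\int_0^\tau\U[h^d]\dd t\Big|-(4+T)\Big)_+.
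\end{equation*}
We use \eqref{transfer} at the level $\lambda(t)$ for the first term, and Corollary~\ref{cor:slope} for the second. This gives
\begin{equation*}
\E\mathcal E\leq C\int_0^Te^{-\lambda(t)}\dd t+C\exp\big(\lambda_0e^{\gamma T}-\tfrac142^{\delta_1\lambda_0}\big)+Ce^\lambda N^{-2\delta}\leq Ce^{-\lambda_0}.
\end{equation*}
If $\sup_{t\leq T}W\geq\lambda$, then $W(\tau)=\lambda(\tau)\geq\lambda_0$. This forces $\mathcal E\geq1$, because $\lambda_0$ is large. Markov's inequality concludes the proof.

(2) Apply Proposition~\ref{prop:reduction} with $d=\ln N/N$ and $y=\ln N$. The function $\Xi$ is negligible in the sense of Section~\ref{sec:6}. By Proposition~\ref{prop:flat}, with probability tending to $1$,
\begin{equation*}
W(t)\leq(C_0+C_1)t\ln N+C_1+1\qquad\text{for all }t\leq\tau.
\end{equ ation*}
Take $T_0<1$ such that $(C_0+C_1)T_0\leq\frac1{200}$. For large $N$, the inequality above implies $\tau>T_0$.
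\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MFL}]
Let $\Omega_\lambda:=\{\sup_{t\leq T}W(t)<\lambda\}$. In both regimes, Theorem~\ref{thm:W} provides $\lambda_N\leq\frac14\ln N$ such that $\P(\Omega_{\lambda_N})\to1$. In regime (1) with $\alpha>0$, it also gives
\begin{equation}\label{tight}
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\P(\Omega_\lambda^c)=0.
\end{equation}
Contiguity follows from \eqref{tight}, since \eqref{transfer} yields
\begin{equation*}
\P(Z_N(t)\in B_N)\leq e^\lambda\mu_t(B_N)+\P(\Omega_\lambda^c).
\end{equation*}

(a) Split $F$ as in Claim~\ref{cl:3} and condition on $z_1$. Then \eqref{xi} gives $\av{|\xi_1|}\leq C\sqrt{\ln N/N}$. The field $U$ is Lipschitz, so Grönwall's lemma and \eqref{transfer} give
\begin{equation*}
\E\Big[\one_{\Omega_\lambda}\sup_{t\leq T}|q_1-\overline q_1|\Big]\leq Ce^\lambda\sqrt{\frac{\ln N}N}.
\end{equation*}
With $\lambda=\lambda_N$ this proves the first assertion, as the torus is bounded. With \eqref{tight} it proves the tightness.

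The points $(\overline q_i(t),\sigma_i)$ are independent with law $f_t$, and have bounded speed. The convergence of $X_N$ thus follows from exchangeability and the law of large numbers.

(b) Assume that $\P(\Omega_\lambda)\geq\frac12$. Conditioned on $\Omega_\lambda$, the law of $Z_N(t)$ is symmetric, with density at most $2e^\lambda$ with respect to $\mu_t$. Its relative entropy is therefore at most $\lambda+\ln2$.

Relative entropy with respect to a product measure is superadditive. We apply this to $\lfloor N/m\rfloor$ disjoint blocks of $m$ vortices, and use Pinsker's inequality. The distance in (b) is then at most
\begin{equation*}
C\sqrt{\frac{m(\lambda+\ln2)}N}+\P(\Omega_\lambda^c).
\end{equation*}
We conclude by taking $\lambda=\lambda_N$, or by \eqref{tight} when $\alpha>0$.

(c) Let $(\psi_s)_{0\leq s\leq t}$ solve
\begin{equation}\label{dual}
\partial_s\psi_s(z)+U\cdot\nabla\psi_s(z)+\int\nabla\psi_s(z')\cdot F(z',z)f_s(z')\dd z'=0,\qquad\psi_t=\psi.
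\end{equation}
By \eqref{ipp}, the symmetry of $g_b$ and Schauder estimates, the nonlocal term is a bounded operator on each space $\mathcal C^{m,1/2}$. Hence \eqref{dual} has a unique smooth solution, which is uniformly bounded in these spaces and continuous with respect to $\alpha_N$.

Set $H(z,z'):=\nabla\psi_s(z)\cdot F(z,z')$. From \eqref{xi} and $\int F(z,\cdot)f=0$ we get
\begin{equation*}
\frac{\dd}{\dd s}\sum_i\psi_s(z_i(s))=\U[H]+O(1),\qquad\frac{\dd}{\dd s}\int\psi_sf_s=0.
\end{equation*}
Splitting $H$ at $|x-x'|=1/N$ and using \eqref{L1L2}, we find $\av{|\U[H]|}\leq C\sqrt{\ln N}$. By \eqref{transfer},
\begin{equation*}
\E\Big[\one_{\Omega_{\lambda_N}}\Big|\sqrt NX_N(t)-\frac1{\sqrt N}\sum_i\Big(\psi_0(z_i(0))-\int\psi_0f_0\Big)\Big|\Big]\leq CN^{-1/4}\sqrt{\ln N}.
\end{equation*}
The central limit theorem for the independent initial data ends the proof.
\end{proof}

\end{document}
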